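\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}\def\N{\mathbb N}\def\bS{\mathbb S}
\def\cO{\mathcal O}\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cR{\mathcal R}
\def\cS{\mathcal S}\def\cC{\mathcal C}\def\fn{\mathfrak n}
\def\Pt{\widetilde P}\def\Dt{\widetilde D}\def\ot{\otimes}
\def\cork{\operatorname{cork}}\def\cx{\operatorname{cx}}\def\gr{\operatorname{gr}}
\def\Tor{\operatorname{Tor}}\def\Sym{\operatorname{Sym}}\def\Map{\operatorname{Map}}

\begin{document}
\title[Actions on highly connected complexes]
{Elementary abelian $p$-groups acting on highly connected complexes: reduction to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

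\begin{abstract}
We use Morava $E$-theory to attach a commutative differential graded algebra of characteristic zero to a sequence of $(\Z/p)^r$-actions on complexes of increasing connectivity. This gives a mod $p$ Allday--Halperin inequality for highly connected complexes. It proves the Halperin--Carlsson conjecture, at every prime, for highly connected complexes whose mod $p$ cohomology is a complete intersection.
\end{abstract}
\maketitle

\section{Introduction and results}\label{intro}
Let $p$ be any prime, let $V=(\Z/p)^r$, and let $H^*(-)$ denote mod $p$ cohomology. By a $V$-complex we mean a finite-dimensional $V$-CW complex. The Halperin--Carlsson conjecture (\cite{Hal}, \cite{Car}) asserts that $\dim H^*(X)\ge2^r$ for every nonempty free $V$-complex $X$. For $p=2$ it was recently proved in \cite{VdB}. For odd $p$ it is open, and its analogue for chain complexes was disproved in \cite{IW}.

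For actions of tori, Sullivan models give the bound of Allday and Halperin \cite{AH}. In \cite{Han}, that argument was carried over to $V$ acting on a product of spheres $X$, provided $p>3\dim X$. We show that Sullivan models are available at {\it every} prime once $X$ is highly connected. The starting point is the calculation of $BP_*(BV)$ in \cite{JW} and \cite{Dav}. By \cite{Dav}, for $p=2$, multiplication by $p$ acts on its main part like $v_r$ times a Dickson invariant. So $p$ is not nilpotent there, although it annihilates $\widetilde H_*(BV;\Z)$. In a suitable limit it can be inverted.

To state the results, let $\beta(X)=\dim H^*(X)$. Let $\cork(X)$ be $r$ minus the largest rank of an isotropy subgroup, so that $\cork(X)=r$ for a free action. For a finite-dimensional augmented $\F_p$-algebra $H$, put
$$T_H(w)=\sum_{s\le w}\dim\Tor_s^H(\F_p,\F_p).$$
The complexity $\cx(X)$ is the least integer $c\ge0$ with $T_{H^*(X)}(w)=O(w^c)$, or $\infty$ if there is none.

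\begin{thm}\label{thm1}
Given $p$, $r$, and $\beta$, there is an integer $N$ such that
$$\cork(X)\le\cx(X)$$
for every $N$-connected $V$-complex $X$ with $\beta(X)\le\beta$.
\end{thm}

Nothing is assumed about the action on homology, about torsion in $H_*(X;\Z)$, or about the degrees in which $H^*(X)$ is nonzero.

Call $H^*(X)$ a {\it complete intersection} if it is finite-dimensional and has the form
\begin{equation}\label{CI}
\bigl(\Lambda(a_1,\ldots,a_k)\ot\F_p[z_1,\ldots,z_l]\bigr)/(g_1,\ldots,g_l),
\end{equation}
where the $g_i$ are a regular sequence of decomposable homogeneous elements. Here $k=0$ if $p=2$. If $p$ is odd, the $a_i$ have odd degree, and the $z_i$ and $g_i$ have even degree.

\begin{cor}\label{HC}
There is an integer $N$, depending only on $p$ and $r$, such that $\beta(X)\ge2^{\cork(X)}$ for every $N$-connected $V$-complex $X$ for which $H^*(X)$ is a complete intersection. In particular, the Halperin--Carlsson conjecture holds for these complexes.
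\end{cor}

For example, fix $p$ and $k$. Theorem \ref{thm1} shows that, for all large $n$, the largest elementary abelian $p$-group acting freely on the Stiefel manifold of $k$-frames in $\mathbb C^n$ has rank exactly $k$. The bound $r\le k$ also follows for any product of $k$ spheres of large dimensions. For products of spheres, this bound was obtained in \cite{AB} when the dimensions are equal (and not $1$, $3$, $7$ if $p=2$), and in \cite{OY} when they are large compared with their differences.

Our $N$ comes from a compactness argument and is not effective. We do not prove the conjecture for arbitrary cohomology rings. The next theorem, however, applies to all of them. It turns any sequence of counterexamples of increasing connectivity into an algebraic counterexample in characteristic zero.

Commutative differential graded algebras (cdga's) over $\Q$ are considered up to quasi-isomorphism and identified with rational $E_\infty$-rings. Tensor products are derived. A module {\it has $m$ cells} if it has a filtration with $m$ quotients, each a suspension of the ground ring.

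\begin{thm}\label{thm2}
Let $X_1,X_2,\ldots$ be $V$-complexes whose connectivities tend to infinity. Suppose that $\cork(X_\nu)=t$ for all $\nu$, and that each $H^*(X_\nu)$ is isomorphic, as an ungraded ring, to a fixed finite ring $H$. Then there are a local $\Q$-algebra $\cO$, with residue field $\kappa$, and a cdga $\cM$ over $\cR=\cO[u^{\pm1}]$, $|u|=2$, with a finite multiplicative filtration $\cR=F_0\cM\to F_1\cM\to\cdots\to\cM$, such that the following hold.
\begin{itemize}
\item[a.] The quotients $\gr_w\cM$ have at most $\dim H$ cells altogether.
\item[b.] There is a map of $\cR$-algebras $\cM\to\kappa[u^{\pm1}]$.
\item[c.] The kernel of $\cO\to\pi_0\cM$ contains a regular sequence of length $t$.
\item[d.] The part of $\cR\ot_{\gr\cM}\cR$ of weight $\le w$ has at most $T_H(w)$ cells.
\end{itemize}
\end{thm}

The ring $\cO$ need not be Noetherian. We deduce Theorem \ref{thm1} and Corollary \ref{HC} from Theorem \ref{thm2} in Section \ref{sec2}. Section \ref{sec3} contains the facts that we need about $E$-theory, and Theorem \ref{thm2} is proved in Section \ref{sec4}.

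\section{Proofs of Theorem \ref{thm1} and Corollary \ref{HC}}\label{sec2}
Here we assume Theorem \ref{thm2}. The argument adapts the one used for tori in \cite{AH}: each odd generator of a minimal model imposes one equation.

\begin{proof}[Proof of Theorem \ref{thm1}]
There are only finitely many $\F_p$-algebras of dimension $\le\beta$. So, if the theorem fails, there is a sequence as in Theorem \ref{thm2} with $T_H(w)=O(w^c)$ and $c<t$. Let $\cM$ be the resulting algebra.

We first build a minimal model. Call a differential $\cR$-module {\it small} if it is homotopically projective and its underlying graded module is finite free. Small modules include models of all finite cell modules. They are closed under cones, tensor products, and summands, hence under symmetric powers. If the differential of a small module has a unit entry, a contractible summand of rank 2 splits off. Thus each small module is equivalent to a {\it minimal} one, whose differential vanishes over $\kappa$.

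Put $\cN^0=\cR$. Suppose that we have a filtered map
$$\cN^{w-1}=\Sym(L_1\oplus\cdots\oplus L_{w-1})\to\cM$$
which is an equivalence on $F_j$ for $j<w$. Here $L_j$ is minimal and has weight $j$, and $F_j$ is spanned by the monomials of weight $\le j$. Represent the cofiber of $F_w\cN^{w-1}\to F_w\cM$ by a minimal module $L_w$. Adjoin $L_w$ freely along the connecting map $\Sigma^{-1}L_w\to F_w\cN^{w-1}$. This gives $\cN^w\to\cM$, which is an equivalence on $F_j$ for $j\le w$. The union $\cN=\Sym(L)$, where $L=\bigoplus L_w$, is a cofibrant filtered model of $\cM$.

The differential of $\kappa\ot_\cO\gr\cN$ is decomposable. Hence its bar construction is $\Sym(\Sigma(\kappa\ot_\cO L))$ with zero differential. This is the usual calculation with the acyclic closure of a minimal Sullivan algebra; see \cite{FHT}. The odd generators of $L$ become polynomial generators there. If there were $c+1$ of them, the dimension in weights $\le w$ would grow at least like $w^{c+1}$, contrary to (d). So $L$ has odd generators $a_1,\ldots,a_k$ with $k\le c$. Multiplying by powers of $u$, we give them degree 1.

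Since $\cN$ is cofibrant, (b) gives a strict map $\bar\varepsilon:\cN\to\kappa[u^{\pm1}]$. It sends each $a_i$ to 0. Lift its values on the even generators, to obtain a map of graded algebras $\varepsilon:\cN\to\cR$ with $\varepsilon(a_i)=0$. Put $f_i=\varepsilon(da_i)\in\cO$. These lie in the maximal ideal, since $\bar\varepsilon d=0$.

By parity, $\varepsilon d$ vanishes on the even generators. The Leibniz rule then gives $\varepsilon d(\cN)\subseteq(f_1,\ldots,f_k)\cR$. So every element of $\cO$ which is a boundary in $\cN$ lies in $(f_1,\ldots,f_k)$. By (c), this ideal contains a regular sequence of length $t$.

Over any commutative ring, this forces the Koszul homology $H_j(f_1,\ldots,f_k)$ to vanish for $j>k-t$ (\cite[Thm 1.6.16]{BH}). But $H_0=\cO/(f_1,\ldots,f_k)\ne0$. Hence $t\le k\le c$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{HC}]
Let $H^*(X)$ be as in (\ref{CI}). Tate's resolution \cite{Tate} of $\F_p$ has $l$ exterior variables and $k+l$ divided power variables, so $\cx(X)\le k+l$. The images $\bar g_i$ of the $g_i$ in $\F_p[z_1,\ldots,z_l]$ are a system of parameters in the square of the maximal ideal. So the quotient by them has dimension at least $2^l$. Comparing Poincar\'e series, we find $\beta(X)\ge2^{k+l}$.

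Take $N$ from Theorem \ref{thm1} with $\beta=2^r$. If $\beta(X)>2^r$, there is nothing to prove. Otherwise $\cork(X)\le k+l$.
\end{proof}

\section{Connective Morava $E$-theory of $BV$}\label{sec3}
The goal of this section is Proposition \ref{free}. It says that a finite spectrum with $V$-action becomes free in $E$-theory after one class is inverted.

Let $E$ be the Lubin--Tate spectrum of the Honda formal group of height $r$ over $\F_p$. Thus $E_*=E_0[u^{\pm1}]$ and $E_0=\Z_p[[u_1,\ldots,u_{r-1}]]$. By \cite{GH}, it is an $E_\infty$-ring, and automorphisms of the formal group act on it by $E_\infty$-maps. Put $q=1+p$, and let $\psi$ be the Adams operation, which fixes $E_0$ and has $\psi(u)=qu$. Let $e=\tau_{\ge0}E$.

Embed $V$ in $T=(S^1)^r$. Let $x_1,\ldots,x_r$ be the Euler classes of the coordinate characters, and put $y_i=ux_i$. Then $P=E^0(BT)=E_0[[y_1,\ldots,y_r]]$, and
$$\Pt=\pi_*e^{BT}=P[u,x_1,\ldots,x_r]/(ux_i-y_i)$$
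is a regular Noetherian graded ring. We have $u^{-1}e^{BV}=E^{BV}$, since each side is the iterated cofiber of the $[p](x_i)$ on $E^{BT}$. We use the following known facts (\cite[\S4]{Dr}, \cite{Str}).
\begin{itemize}
\item $E^0(BV)$ is finite free over $E_0$, and is \'etale after $p$ is inverted.
\item Its quotient $D$ which classifies level structures is finite flat over $E_0$. It is a regular local ring with regular system of parameters $y_1,\ldots,y_r$.
\end{itemize}
Since $[q]$ is the identity on points of order $p$, the operation $\psi$ fixes $E^0(BV)$. So it acts on $\pi_{2j}E^{BV}$ by $q^j$.

Let $\Dt$ be the image of $\Pt$ in $D[u^{\pm1}]$. This is the extended Rees algebra of the maximal ideal of $D$. It is a Noetherian domain of characteristic zero, with
\begin{equation}\label{Rees}
\Dt/u=\F_p[x_1,\ldots,x_r].
\end{equation}
Let $\cS$ be the set of homogeneous elements of $\Pt$ with nonzero image in $\Dt$. It contains $u$ and all nonzero integers. By the facts above,
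\begin{equation}\label{field}
\cS^{-1}\pi_*e^{BV}=\operatorname{Frac}(D)[u^{\pm1}].
\end{equation}

For a closed subgroup $K\subseteq T$, a {\it finite $K$-module} will mean a functor from $BK$ to perfect $e$-modules. Coinduction $Z\mapsto\Map(K',Z)^{hK}$ to a larger closed subgroup $K'$ preserves finiteness, since $K'/K$ is a compact manifold.

If $Z$ is a finite $K$-module, then $\pi_*Z^{hK}$ is finitely generated over $\Pt$. Indeed, by coinduction we may take $K=T$. The homotopy fixed point spectral sequence is then finitely generated over the Noetherian ring $e_*[x_1,\ldots,x_r]$ of permanent cycles. So it stops at a finite page, and lifts of generators of $E_\infty$ generate, by completeness.

For a finite $V$-module $Q$, put $\Psi(Q)=\cS^{-1}\pi_*Q^{hV}$. This is a finite-dimensional vector space over the graded field (\ref{field}). Let $\bS$ denote the $p$-complete sphere spectrum. Actions of $V$ on spectra are always in the Borel sense.

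\begin{lem}\label{Smith}
If $V$ acts on an $\bS$-module $W$ with $m$ cells, then $\dim\Psi(e\ot W)\le m$.
\end{lem}
\begin{proof}
The kernel of $P\to D$ is generated by elements $\rho_1,\ldots,\rho_r$ which, together with the $y_i$, form a regular system of parameters of $P$. Let $M=u^{-1}(e\ot W)^{hV}$. Write $M/(\rho)$, and so on, for iterated cofibers. Lengths are taken over the graded ring $P[u^{\pm1}]$.

The $\rho_i$ vanish in (\ref{field}). So the length of $\pi_*(M/(\rho))$ at the prime $(\rho)$ is $2^r\dim\Psi(e\ot W)$.

Now cone off $y_1,\ldots,y_r$ in turn. Let $\mathfrak q_i=(\rho,y_1,\ldots,y_i)$. If $J$ is a finitely generated module killed by a power of $\mathfrak q_{i-1}$, then the length of $J/y_iJ$ at $\mathfrak q_i$ is at least the length of $J$ at $\mathfrak q_{i-1}$. Hence $2^r\dim\Psi(e\ot W)$ is at most the length of $\pi_*(M/(\rho,y))$.

By the Gysin sequence, $M/(y)\simeq\Map(T,E\ot W)^{hV}$, with $E^{BT}$ acting through $E$. The torus $T/V$ has $2^r$ cells, so this $E$-module has $2^rm$ cells. Finally, $\pi_*(E/(\rho))$ has length 1. So $\pi_*(M/(\rho,y))$ has length at most $2^rm$.
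\end{proof}

\begin{lem}\label{ideal}
If $Q$ and $Q'$ are finite $V$-modules and $\Psi(Q)=0$, then $\Psi(Q\ot_eQ')=0$.
\end{lem}
\begin{proof}
Since $V$ is abelian, its action on the factor $Q$ alone gives an $e^{BV}$-linear action on $M=(Q\ot_eQ')^{hV}$. Suppose that the rational vector space $\cS^{-1}\pi_*M$ is nonzero. Then some subgroup $V'$ of index $p$ has nonzero invariants in it. Choose a primitive character $\chi$ of $T$ with $V\cap\ker\chi=V'$. Put $T'=\ker\chi$ and $K=\ker\chi^p=T'V$.

Let $\fn=(p,u_1,\ldots,u_{r-1},u)$, the kernel of $\Pt\to\F_p[x_1,\ldots,x_r]$. By (\ref{Rees}), every homogeneous element outside $\fn$ lies in $\cS$. We claim that, for finite $K$-modules $Z$ and $Z'$, the map
\begin{equation}\label{Kun}
Z^{hK}\ot_{e^{BK}}Z'^{hK}\to(Z\ot_eZ')^{hK}
\end{equation}
is an equivalence after these elements are inverted.

We have $\pi_*e^{BK}=\Pt/[p](x_\chi)$. Here $x_\chi\notin\fn$, and $[p](x_\chi)/x_\chi\equiv p$ mod $u$. So the localized ring is regular. Thus the localizations of $Z^{hK}$ and $Z'^{hK}$ are perfect, and the localized cofiber of (\ref{Kun}) has finitely generated homotopy. By Nakayama's lemma, it suffices to treat $Z/(p,u_1,\ldots,u_{r-1},u)$ in place of $Z$. This has finite total homotopy. Since $\pi_0K$ is a $p$-group, it is a finite extension of suspensions of $H\F_p=e/(p,u_1,\ldots,u_{r-1},u)$ with trivial action. For these, (\ref{Kun}) is an equivalence, because it is one for $e$. This proves the claim.

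Take $Z$ and $Z'$ to be coinduced from $Q$ and $Q'$. Then $Z^{hK}=Q^{hV}$, so $\cS^{-1}(Z\ot_eZ')^{hK}=0$. On the other hand,
$$(Z\ot_eZ')^{hK}\simeq\Map(K,Q\ot_eQ')^{h(V\times V)},$$
where $(v,v')$ translates $K$ by $v/v'$. Taking fixed points of the diagonal subgroup first, we identify this with $\Map(K,M)^{hV}\simeq\Map(T',M)^{hV'}$. This is a finite limit, so it commutes with inverting $\cS$. The localization has $\Map(T'/V',(\cS^{-1}M)^{hV'})\ne0$ as a summand, a contradiction.
\end{proof}

\begin{prop}\label{free}
Let $V$ act on an $\bS$-module $W$ with $m$ cells. Then there is an equivariant map from a sum of at most $m$ suspensions of $e$, with trivial action, to $e\ot W$, such that some $s\in\cS$ acts as zero on its cofiber.
\end{prop}
\begin{proof}
By Lemma \ref{Smith}, $\Psi(e\ot W)$ has a basis consisting of at most $m$ elements of $\pi_*(e\ot W)^{hV}$. These define the map. Its cofiber $Q$ has $\Psi(Q)=0$. Apply Lemma \ref{ideal} with $Q'$ the dual of $Q$. It shows that some $s\in\cS$ annihilates the identity map of $Q$.
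\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec4}
We filter the cochains of $X_\nu$, show that the pieces converge, and then pass to a reduced product. Reduced products are used to algebraize chromatic homotopy theory in \cite{BSS}. There the prime tends to infinity, while here it is fixed. We shall freely replace $(X_\nu)$ by a subsequence.

\subsection*{The filtration}
Let $d_\nu=(d_{1,\nu},\ldots,d_{m,\nu})$ be the degrees of a homogeneous basis of $\widetilde H^*(X_\nu)$. Each entry tends to infinity. After a diagonal passage to a subsequence, for every $a\in\Z^m$ the sequence $a\cdot d_\nu$ is eventually constant or tends to $\pm\infty$. We may also assume that the parity of $d_{i,\nu}$ does not depend on $\nu$. Call $a$ {\it admissible} if $a\cdot d_\nu$ does not tend to $-\infty$. Let $\epsilon_i$ be the $i$th unit vector.

\begin{lem}\label{weights}
There is a vector $\omega$ of positive integers such that $a\cdot\omega\ge0$ for each admissible $a$ which has all entries in $[-2,2]$ or lies in some $\N^m-\epsilon_i$.
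\end{lem}
\begin{proof}
By Dickson's lemma, the admissible vectors in $\N^m-\epsilon_i$ have finitely many minimal elements. So only finitely many inequalities are required. Suppose that they have no positive rational solution. By Farkas' lemma, some nonnegative combination $a$ of these admissible vectors is nonzero and has all entries $\le0$. Then $a\cdot d_\nu$ is bounded below and also tends to $-\infty$, which is absurd.
\end{proof}

For $w\ge0$, put
$$\phi_\nu(w)=\max\{a\cdot d_\nu:\ a\in\N^m,\ a\cdot\omega\le w\}.$$
This function is nondecreasing and superadditive, with $\phi_\nu(0)=0$. If $\omega_i\le w$, then $d_{i,\nu}\le\phi_\nu(w)$. If $\omega_i>w$, then $d_{i,\nu}-\phi_\nu(w)\to\infty$, by Lemma \ref{weights}. Choose $b^0_\nu\to\infty$ so that $2b^0_\nu$ is less than each of these finitely many differences.

Let $\bS_b=\tau_{<2b}\bS$. Then $A_\nu=\Map(X_\nu,\bS_{b^0_\nu})$ is an $E_\infty$-algebra over $\bS_{b^0_\nu}$ with $V$-action. As a module it has cells in dimensions $0$ and $-d_{i,\nu}$. Put
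$$F_wA_\nu=\tau_{\ge-\phi_\nu(w)}A_\nu.$$
The Whitehead tower is lax symmetric monoidal and $\phi_\nu$ is superadditive. So this is a filtered $E_\infty$-algebra with $V$-action.

A cell of dimension $-d$ has its homotopy in degrees $[-d,-d+2b^0_\nu)$. Hence $F_wA_\nu$ is equivalent to the quotient of $A_\nu$ by the skeleton formed by the cells with $\omega_i>w$. In particular, $F_0A_\nu=\bS_{b^0_\nu}$, and $F_wA_\nu=A_\nu$ for $w\ge\max\omega_i$. For $w>0$, the module $\gr_wA_\nu$ has one cell for each $i$ with $\omega_i=w$.

For large $\nu$, the equation $d_{i,\nu}+d_{j,\nu}=d_{l,\nu}$ implies $\omega_i+\omega_j=\omega_l$, again by Lemma \ref{weights}. So the homotopy ring of $\F_p\ot\gr A_\nu$ is isomorphic to $H$.

Let $B_{w,\nu}$ be the weight $w$ part of the bar construction on $\gr A_\nu$. It is a finite colimit of tensor products of at most $w$ of the modules $\gr_jA_\nu$, $j>0$. A minimal cell structure on it has $\dim\pi_*(\F_p\ot B_{w,\nu})$ cells. By the bar spectral sequence,
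\begin{equation}\label{barbound}
B_{0,\nu},\ldots,B_{w,\nu}\text{ have at most }T_H(w)\text{ cells altogether.}
\end{equation}

\subsection*{Convergence}
Each sequence $(\gr_wA_\nu)_\nu$ or $(B_{w,\nu})_\nu$ has boundedly many cells. Their dimensions have the form $a\cdot d_\nu+j$, with $(a,j)$ in a fixed finite set. Let $(Z_\nu)$ be one of these sequences. After passing to a subsequence, the number $m'$ of its cells is constant.

\begin{lem}\label{compact}
After passing to a further subsequence, there are $\bS$-modules $W^1,\ldots,W^l$ with $V$-action, having at most $m'$ cells altogether, vectors $a^1,\ldots,a^l$, and a sequence $b'_\nu\to\infty$, with the following property. If $\nu$ is large and $2\le b\le b'_\nu$, then the base change of $Z_\nu$ to $\bS_b$ has an equivariant filtration with quotients $Z^1_\nu,\ldots,Z^l_\nu$ satisfying
$$Z^i_\nu/p^{2b}\simeq\Sigma^{a^i\cdot d_\nu}(\bS_b\ot W^i)/p^{2b}$$
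as $\bS_b$-modules with $V$-action.
\end{lem}
\begin{proof}
The cells fall into clusters of bounded width, and the gaps between clusters tend to infinity. Make a base change to $\bS_b$, with $b\to\infty$ and $2b$ smaller than the gaps. The Postnikov filtration then separates the clusters equivariantly. After a suspension, we may therefore assume that all cells lie in a fixed range of dimensions.

By \cite{Bur}, the Moore spectra $\bS/p^{2j}$, $j\ge2$, form a tower of $E_1$-rings. So do the spectra $K_j=\bS_j\ot\bS/p^{2j}$, and their limit is $\bS$. Each $K_j$ has finite total homotopy. Hence there are finitely many equivalence classes of $K_j$-modules with boundedly many cells in our range. Each has finitely many $V$-actions up to equivalence, since its space of automorphisms has finite total homotopy.

Pass to a diagonal subsequence for which each $K_j\ot Z_\nu$ is eventually equivalent to a fixed module $W_j$ with $V$-action. Choose equivalences $K_j\ot_{K_{j+1}}W_{j+1}\simeq W_j$, and put $W=\lim W_j$.

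We claim that $K_j\ot W\simeq W_j$, and that $W$ has $n$ cells, where $n=\dim\pi_*(\F_p\ot_{K_j}W_j)$. Neither statement involves the action, so we can use induction on $n$. If $n=0$, all $W_j$ are zero. Otherwise the lowest homotopy groups of the $W_j$ form a tower of surjections. So some element of $\pi_*W$ has nonzero image in $\pi_*(\F_p\ot_{K_j}W_j)$. Coning it off gives a compatible system with $n$ reduced by 1. This proves the claim.

Now let $b'_\nu$ tend to infinity slowly enough that $K_{b'_\nu}\ot Z_\nu\simeq W_{b'_\nu}$.
\end{proof}

Apply the lemma to each of our countably many sequences, and take a diagonal subsequence. Choose one sequence $b_\nu\to\infty$, with $2\le b_\nu\le b^0_\nu$, which is eventually less than each resulting $b'_\nu$. We also require that $X_\nu$ be $2rb_\nu$-connected. From now on, all objects are base changed to $\bS_{b_\nu}$. Put $e_b=\tau_{<2b}e$. This is an $E_\infty$-algebra over $\bS_b$, and it is equivalent to $e/u^b$ as an $e$-module.

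\subsection*{The Dickson invariants}
Let $c_i\in\F_p[x_1,\ldots,x_r]$, $0\le i<r$, be the coefficient of $z^{p^i}$ in $\prod_\lambda(z-\lambda)$, where $\lambda$ runs over all linear forms. These form a regular sequence. Lift them to homogeneous polynomials over $\Z$, and regard the lifts as elements of $\Pt$.

On a subgroup $V'$ of rank $\le r-t$, the product is a $p^t$th power. So $c_0,\ldots,c_{t-1}$ vanish in $H^*(BV';E_0)$. By multiplicativity of the Postnikov filtration, they are nilpotent in $e_b^*(BV')$. A class which vanishes on every orbit of a finite-dimensional $V$-complex is nilpotent, by induction on skeleta. Hence there are integers $n_\nu\ge1$ with
\begin{equation}\label{nilp}
c_i^{n_\nu}=0\ \text{ in }\ e_{b_\nu}^*((X_\nu)_{hV}),\qquad0\le i<t.
\end{equation}

\subsection*{The ground ring}
Consider the product, over all $\nu$, of the $\infty$-categories of $\bS_{b_\nu}$-modules with $V$-action. Let $\cC_0$ be a small stable symmetric monoidal full subcategory containing all sequences mentioned in this section. Let $\cC=\operatorname{Ind}(\cC_0)$, and let $\Gamma$ denote the spectrum of maps from the unit. This functor is lax symmetric monoidal and preserves colimits. On $\cC_0$ it is given by $\Gamma(Z)=\prod_\nu Z_\nu^{hV}$.

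Start with the commutative algebra $(e_{b_\nu})_\nu$, with trivial action. Invert the constant sequences $s\in\cS$, and also the idempotent sequences $(0,\ldots,0,1,1,\ldots)$. Call the result $U_0$. It is a $\Q$-algebra.

Let $G$ be the group of integer sequences generated by $(b_\nu)$, $(n_\nu)$, and the $(\lfloor d_{i,\nu}/2\rfloor)$. For each $g$ in a basis of $G$, freely adjoin to $U_0$ a map $\beta_g$ from the invertible object $(S^{-2g_\nu})_\nu$, and invert it. Since we are working over $\Q$ and these spheres are even, the result is
$$U_1=\bigoplus_{g\in G}\Sigma^{-2g}U_0.$$

For a sequence $J=(J_\nu)$ of graded $\Pt$-modules, let $\langle J\rangle$ be obtained from $\bigoplus_{g\in G}\prod_\nu(J_\nu)_{*+2g_\nu}$ by inverting $\cS$ and the idempotents. This is an exact functor of $J$. It vanishes if one element of $\cS$ annihilates almost all $J_\nu$. For $Z\in\cC_0$, we have
\begin{equation}\label{Gamma}
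\pi_*\Gamma(U_1\ot Z)=\bigl\langle\pi_*(e_{b_\nu}\ot Z_\nu)^{hV}\bigr\rangle.
\end{equation}

\begin{lem}\label{ring}
Let $\cO_1=\pi_0\Gamma(U_1)$.
\begin{itemize}
\item[a.] $\pi_*\Gamma(U_1)=\langle\Dt/u^{b_\nu}\rangle=\cO_1[u^{\pm1}]$, and $(p^{b_\nu})_\nu=0$ in $\cO_1$.
\item[b.] The elements $\xi_i=(x_i^{b_\nu})_\nu$, $1\le i\le r$, form a regular sequence in $\cO_1$. So do the elements $\gamma_i=(c_i^{n_\nu})_\nu$, $0\le i<t$, provided that they generate a proper ideal.
\item[c.] As an $E_\infty$-ring, $\Gamma(U_1)$ is equivalent to $\cO_1[u^{\pm1}]$ with zero differential.
\end{itemize}
\end{lem}
\begin{proof}
(a) Let $\bar P$ be the image of $\Pt$ in $\pi_*e^{BV}$. The maps $\pi_*e^{BV}\leftarrow\bar P\to\Dt$ have finitely generated kernels and cokernels. By (\ref{field}), these are annihilated by one element of $\cS$. Hence $\langle\pi_*e^{BV}\rangle=\langle\Dt\rangle$. The element $(u^{b_\nu})_\nu$ acts injectively on this, so (\ref{Gamma}) gives the first equation. The second holds because $\Dt$ is even and $u\in\cS$. Finally, $p\in u\Dt$ by (\ref{Rees}).

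(b) By (\ref{Rees}), the sequences $u^b,x_1^b,\ldots,x_r^b$ and $u^b,c_0^n,\ldots,c_{t-1}^n$ are regular in $\Dt$. By exactness, each $\xi_i$ or $\gamma_i$ is a nonzerodivisor modulo its predecessors. Suppose that the $\xi_i$ generate the unit ideal. Then a fixed nonzero element of $\Dt$ lies in $(u,x_1,\ldots,x_r)^{b_\nu}$ for all large $\nu$. This contradicts Krull's intersection theorem.

(c) We use a grading automorphism, as in \cite{Sul}. The operation $\psi$ acts on each $e_b$ and preserves $\cS$, so it acts on $U_0$. Extend it to $U_1$ by $\psi(\beta_g)=(q^{-g_\nu})_\nu\,\beta_g$. By (a), it then acts on $\pi_{2j}\Gamma(U_1)$ by $q^j$.

For $j\ne0$, the number $q^j-1$ is invertible. So the equalizer of $\psi$ and the identity has $\pi_0=\cO_1$, and has no homotopy in positive degrees. Its connective cover gives an $E_\infty$-map from the discrete ring $\cO_1$ to $\Gamma(U_1)$. Freely adjoin $u$ and invert it, to obtain the equivalence.
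\end{proof}

Choose a prime ideal of $\cO_1$ containing the $\xi_i$. Let $\cO$ and $U$ be the localizations of $\cO_1$ and $U_1$ at this prime. Then $\Gamma(U)=\cR=\cO[u^{\pm1}]$. The functor $\Gamma$ is a symmetric monoidal equivalence from the thick subcategory of $U$-modules generated by $U$ to the category of perfect $\cR$-modules.

\begin{lem}\label{cells}
If $Z=(Z_\nu)$ is as in Lemma \ref{compact}, then the $U$-module $U\ot Z$ has at most $m'$ cells.
\end{lem}
\begin{proof}
We may ignore finitely many $\nu$. Base change the map of Proposition \ref{free} to each $e_{b_\nu}$. This shows that $U\ot W^i$ is free, of some rank $l_i$ which is at most the number of cells of $W^i$. On $U$-modules, suspension by $a^i\cdot d_\nu$ agrees with suspension by a fixed integer, by the choice of $G$.

Since $(p^{2b_\nu})_\nu=0$ in $\cO$, Lemma \ref{compact} shows that $(U\ot Z^i)\oplus\Sigma(U\ot Z^i)$ is free of rank $2l_i$. Since $\cO$ is local, $U\ot Z^i$ is free of rank $l_i$. These modules are the quotients of a filtration of $U\ot Z$.
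\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Put $F_w\cM=\Gamma(U\ot(F_wA_\nu)_\nu)$. This is a filtered $E_\infty$-algebra over $\cR$, with $F_0\cM=\cR$. Its eventual value is $\cM=\Gamma(U\ot(A_\nu)_\nu)$.

Part (a) is Lemma \ref{cells}, applied to the sequences $(\gr_wA_\nu)_\nu$. That lemma also shows that $\Gamma(U\ot-)$ preserves tensor products of these sequences. So it takes $(B_{w,\nu})_\nu$ to the weight $w$ part of $\cR\ot_{\gr\cM}\cR$. Part (d) now follows from Lemma \ref{cells} and (\ref{barbound}).

For (b), let $Y_\nu=(S^{2b_\nu-1})^r$ with its standard free $V$-action. Since $X_\nu$ is $2rb_\nu$-connected, there is an equivariant map $Y_\nu\to X_\nu$. These maps give a map of $\cR$-algebras
$$\cM\to\cM'=\Gamma\bigl(U\ot(\Map(Y_\nu,\bS_{b_\nu}))_\nu\bigr).$$
By the Gysin sequence, $\cM'$ is the iterated cofiber of $\xi_1,\ldots,\xi_r$ on $\cR$. So $\pi_*\cM'=\cR/(\xi_1,\ldots,\xi_r)$, by Lemma \ref{ring}(b). Nullhomotopies of the $\xi_i$ give an algebra map from the Koszul algebra of $\xi_1,\ldots,\xi_r$ to $\cM'$, and this map is an equivalence. The Koszul algebra maps to $\kappa[u^{\pm1}]$, because the $\xi_i$ lie in the maximal ideal. This proves (b).

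Finally, $e_{b_\nu}\ot A_\nu\simeq\Map(X_\nu,e_{b_\nu})$, since $X_\nu$ has finite mod $p$ homology and $e_{b_\nu}$ is $p$-complete. By (\ref{nilp}) and (\ref{Gamma}), the elements $\gamma_0,\ldots,\gamma_{t-1}$ vanish in $\pi_0\cM$. By (b), they lie in the maximal ideal of $\cO$. By Lemma \ref{ring}(b), they form a regular sequence. This proves (c).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} A.Adem and W.Browder, {\em The free rank of symmetry of $(S^n)^k$}, Invent. Math. {\bf 92} (1988) 431--440.
\bibitem{AH} C.Allday and S.Halperin, {\em Lie group actions on spaces of finite rank}, Quart. J. Math. Oxford {\bf 29} (1978) 63--76.
\bibitem{BSS} T.Barthel, T.Schlank, and N.Stapleton, {\em Chromatic homotopy theory is asymptotically algebraic}, Invent. Math. {\bf 220} (2020) 737--845.
\bibitem{BH} W.Bruns and J.Herzog, {\em Cohen--Macaulay rings}, Cambridge Univ. Press (1993).
\bibitem{Bur} R.Burklund, {\em Multiplicative structures on Moore spectra}, arXiv:2203.14787.
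\bibitem{Car} G.Carlsson, {\em Free $(\Z/2)^k$-actions and a problem in commutative algebra}, Lecture Notes in Math. {\bf 1217} (1986) 79--83.
\bibitem{Dav} D.M.Davis, {\em $BP$-homology of elementary abelian 2-groups: $BP$-module structure}, arXiv preprint (2017).
\bibitem{Dr} V.G.Drinfeld, {\em Elliptic modules}, Math. USSR Sbornik {\bf 23} (1974) 561--592.
\bibitem{FHT} Y.F\'elix, S.Halperin, and J.-C.Thomas, {\em Rational homotopy theory}, Springer (2001).
\bibitem{GH} P.G.Goerss and M.J.Hopkins, {\em Moduli spaces of commutative ring spectra}, London Math. Soc. Lecture Notes {\bf 315} (2004) 151--200.
\bibitem{Hal} S.Halperin, {\em Rational homotopy and torus actions}, London Math. Soc. Lecture Notes {\bf 93} (1985) 293--306.
\bibitem{Han} B.Hanke, {\em The stable free rank of symmetry of products of spheres}, Invent. Math. {\bf 178} (2009) 265--298.
\bibitem{IW} S.B.Iyengar and M.E.Walker, {\em Examples of finite free complexes of small rank and small homology}, Acta Math. {\bf 221} (2018) 143--158.
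\bibitem{JW} D.C.Johnson and W.S.Wilson, {\em The Brown--Peterson homology of elementary $p$-groups}, Amer. J. Math. {\bf 107} (1985) 427--453.
\bibitem{OY} O.B.Okutan and E.Yal\c{c}\i n, {\em Free actions on products of spheres at high dimensions}, Algebr. Geom. Topol. {\bf 13} (2013) 2087--2099.
\bibitem{Str} N.P.Strickland, {\em Finite subgroups of formal groups}, J. Pure Appl. Algebra {\bf 121} (1997) 161--208.
\bibitem{Sul} D.Sullivan, {\em Infinitesimal computations in topology}, Publ. Math. IH\'ES {\bf 47} (1977) 269--331.
\bibitem{Tate} J.Tate, {\em Homology of Noetherian rings and local rings}, Illinois J. Math. {\bf 1} (1957) 14--27.
\bibitem{VdB} K.VandeBogert, {\em Carlsson's conjecture and the generalized total rank conjecture in characteristic two}, arXiv:2607.22844.
\end{thebibliography}
\end{document}
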